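\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\sn}{\mathfrak{S}_n}
\newcommand{\Res}{\mathop{\mathrm{Res}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{center}
{\large\bf The Class Multiplication Problem in Genus Zero}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We enumerate the transitive factorizations
$\sigma_0\sigma_1\cdots\sigma_m=1$ of genus zero in the symmetric group
$\sn$ according to the cycle types of all $m+1$ factors. No factor is
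required to be an $n$-cycle. The generating function is a single
coefficient of the solution of an explicit triangular system of
equations. In particular this counts planar maps by vertex degrees and
face degrees simultaneously, and it gives a polynomial-time algorithm
when the number of distinct cycle lengths is bounded. We deduce that for
every sufficiently large $D$, the number of rooted planar maps with $n$
edges in which all vertices and all faces have degree at most $D$ is
asymptotic to $C_D\beta_D^{\,n}n^{-5/2}$.
\end{abstract}

\section{Introduction.} \label{sec1}
Let $\lambda^0,\dots,\lambda^m$ be partitions of $n$, with $m\geq 1$, and
write $\ell(\lambda)$ for the number of parts of $\lambda$. A
\emph{factorization} of type $(\lambda^0,\dots,\lambda^m)$ is a tuple of
permutations $\sigma_i\in\sn$, where $\sigma_i$ has cycle type
$\lambda^i$, such that $\sigma_0\sigma_1\cdots\sigma_m=1$. To count
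factorizations is to multiply conjugacy classes of $\sn$. By the
exponential formula it suffices to count those that generate a transitive
group. Such a factorization has a \emph{genus} $g\geq 0$, given by
  \beq \ell(\lambda^0)+\cdots+\ell(\lambda^m)=(m-1)n+2-2g.
    \label{eq:genus} \eeq
Let $(n-1)!\,h(\lambda^0,\dots,\lambda^m)$ be the number of transitive
factorizations of genus zero of the given type. Then $h$ is an integer.
For $m=2$ it is the number of rooted planar hypermaps with prescribed
vertex, edge and face degrees. If moreover all parts of $\lambda^0$ equal
2, then it is the number of rooted planar maps with vertex degrees
$\lambda^1$ and face degrees $\lambda^2$.

Most exact results on class multiplication make one of two concessions.
The first is to take one factor to be an $n$-cycle, as Goulden and Jackson
\cite{g-j} do in genus zero and Stanley \cite{stanley} does in all genera.
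The second is to keep track of at most two cycle types, recording only the
number of cycles of each remaining factor \cite{bccg}\cite{bm-s}. The
problem with three cycle types includes the enumeration of ``dually
weighted graphs.'' For these, Di Francesco and Itzykson \cite{df-i} gave a
character expansion. Kazakov, Staudacher and Wynter
\cite{ksw1}\cite{ksw2} derived planar equations from it by a nonrigorous
saddle point argument, and solved special cases. Guionnet and Ma\"{\i}da
\cite{g-m} justified a variational formula for a related matrix integral
under positivity assumptions. Engel and Smillie \cite{e-s} enumerated
three families in which the degree bounds force nonnegative curvature.

Our first result (Theorem~\ref{thm1}) determines the generating function
for $h(\lambda^0,\dots,\lambda^m)$ for every $m$, with neither concession.
It extends to arbitrary cycle types the multiplicativity of the
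$S$-transform, which by Nica and Speicher \cite{n-s} governs the case of
an $n$-cycle. Our equations have close analogues in the work of Kazakov,
Staudacher and Wynter, and should be regarded as a general and rigorous
form of theirs. The proof is algebraic and uses no saddle point. One
consequence (Corollary~\ref{cor:poly}) is that $h$ can be computed in
polynomial time when the number of distinct parts is bounded.

Our second result is asymptotic. Tutte \cite{tutte1} showed that the
number of rooted planar maps with $n$ edges is asymptotic to
$2\pi^{-1/2}12^nn^{-5/2}$. The exponent $-5/2$ is expected to be
universal. It is known to persist when the face degrees alone, or the
vertex degrees alone, are restricted \cite{b-c}; see also \cite{d-p} for
the effect of marking the vertices of one degree. We show
(Theorem~\ref{thm2}) that it persists for all vertex and face weights near
the uniform ones, in a norm weak enough to allow both kinds of degree to
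be bounded. We know of no earlier asymptotic enumeration of an
exponentially growing family of this kind.

\section{The generating function.} \label{sec2}
Let $K$ be the ring obtained from the polynomial ring over $\qq$ in the
indeterminates $q_k$ and $p_{ik}$ ($1\leq i\leq m$, $k\geq 1$) by
inverting $p_{11},\dots,p_{m1}$. Put
$q_\lambda=q_{\lambda_1}q_{\lambda_2}\cdots$, define $p_{i,\lambda}$
similarly, and let
  $$ N=\sum_{n\geq 1}t^n\sum_{\lambda^0,\dots,\lambda^m\vdash n}
    h(\lambda^0,\dots,\lambda^m)\,
    q_{\lambda^0}\,p_{1,\lambda^1}\cdots p_{m,\lambda^m}. $$
Let $F\in tK[[t]]$ be defined by $t\,\partial F/\partial t=N$.

We work in the ring $\cL=K((z))[[t]]$, and $[z^j]f\in K[[t]]$ denotes the
coefficient of $z^j$ in $f\in\cL$. We need two subgroups of the group of
units of $\cL$. The first is the group $\cP$ of units of $K[[z,t]]$, and
the second is $\cM=1+tz^{-1}K[z^{-1}][[t]]$.

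\begin{theorem} \label{thm1}
There are unique series $S_1,\dots,S_m\in\cP$ and $H\in\cM$ such that
$[z^{-1}]H=0$ and, for all $k\geq 1$ and $1\leq i\leq m$,
  \begin{align}
   [z^{k-1}]\,(S_iH)^{-k} &= k\,p_{ik}, \label{eq:sys1}\\
   [z^{-k-1}]\,(S_1\cdots S_mH)^{k} &= -k\,q_kt^k. \label{eq:sys2}
  \end{align}
In terms of these series,
  $$ N=-[z^{-2}]H. $$
More precisely,
  \beq k^2\frac{\partial F}{\partial p_{ik}}=-[z^{-k-1}](S_iH)^k,\qquad
    k^2\frac{\partial F}{\partial q_k}=
    t^k\,[z^{k-1}](S_1\cdots S_mH)^{-k}. \label{eq:grad} \eeq
\end{theorem}

For instance, when $m=2$ the first two steps of the solution give
  $$ N=q_1p_{11}p_{21}\,t+\left(q_2p_{12}p_{21}^2+q_2p_{11}^2p_{22}
     +q_1^2p_{12}p_{22}\right)t^2+\cdots. $$

The proof requires three lemmas. Call $f\in\cL$ a \emph{coordinate} if its
reduction modulo $t$ is $z$ times a unit of $K[[z]]$. A coordinate can be
substituted into any element of $\cL$, by Taylor's formula in $t$. The
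coordinates form a group under substitution, and the residue of a
differential $f\,dg$ is the same in every coordinate. Taking logarithms
and separating negative from nonnegative powers of $z$, we see that every
coordinate is uniquely of the form $zSH$ with $S\in\cP$ and $H\in\cM$.

Let $z=u(\xi)$ be a coordinate in the variable $\xi$, and let $\xi=zSH$ be
its inverse. We call $S$ and $H$ the \emph{factors} of $u$. We say that
$u$ is \emph{centered} if $[\xi^0]u=0$, and we then write
  $$ u=\sum_{k\geq 1}\left(a_k\xi^k+b_k\xi^{-k}\right). $$
Lemmas~\ref{lem:lag} and \ref{lem:tri} hold, with the same proofs, when
$K$ is replaced by any commutative $\qq$-algebra in which the $p_{i1}$ are
units.

\begin{lemma} \label{lem:lag}
Let $u$ be a coordinate with factors $S$ and $H$, and let $a$ be the
coefficient of $t^0\xi$ in $u$. Then
  \begin{align}
   \log H &= -\sum_{j\geq 1}\frac{z^{-j}}{j}\,[\xi^0]u^j,
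     \label{eq:H}\\
   S^{-1} &= a\exp\left([\xi^0]\log\frac{u(\xi)-z}{a\xi}\right),
     \label{eq:S}
  \end{align}
where the last logarithm is expanded in powers of $z$ and $t$. In
particular $u$ is centered if and only if $[z^{-1}]H=0$, and in that case
  \beq ka_k=[z^{k-1}](SH)^{-k},\qquad kb_k=-[z^{-k-1}](SH)^k.
    \label{eq:ab} \eeq
\end{lemma}

\proof
Put $E=\log(aSH)$, so that $d\xi/\xi=dz/z+dE$. For $j\neq 0$ we have
$[\xi^0]u^j=\Res z^j\,d\xi/\xi=-j[z^{-j}]E$. The values $j>0$ give
\eqref{eq:H}. The values $j<0$, together with
  $$ [\xi^0]\log\frac{u}{a\xi}=-\Res E\left(\frac{dz}{z}+dE\right)
    =-[z^0]E, $$
give \eqref{eq:S}. Finally
$[\xi^j]u=\Res z\,\xi^{-j-1}d\xi=\frac1j\Res\xi^{-j}dz$ for $j\neq0$,
which is \eqref{eq:ab}.
\qed

\begin{lemma} \label{lem:tri}
(a) A centered coordinate is determined by $H$ and $a_1,a_2,\dots$.

(b) A centered coordinate is determined by $S$ and $b_1,b_2,\dots$.

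(c) The system \eqref{eq:sys1}--\eqref{eq:sys2} has a unique solution with
$[z^{-1}]H=0$. The coefficient of $t^j$ in $H$ has degree at most $2j$ in
$z^{-1}$.
\end{lemma}

\proof
Let $S_{j,l}$ and $H_{j,l}$ denote the coefficients of $t^jz^l$. For
$j\geq 1$, the coefficient of $t^jz^{-k-1}$ in $(SH)^k$ is
  $$ kS_{0,0}^{\,k}\,H_{j,-k-1} $$
plus terms involving only the $H_{j,l}$ with $l<-k-1$ and coefficients of
lower order in $t$. The coefficient of $t^j$ in $H$ is a polynomial in
$z^{-1}$, so it is determined from its lowest power of $z$ upward. This
proves (b).

Similarly $a=S_{0,0}^{-1}$, and for $(j,k)\neq(0,1)$ the coefficient of
$t^jz^{k-1}$ in $(SH)^{-k}$ is
  $$ -kS_{0,0}^{-k-1}\,S_{j,k-1} $$
plus terms involving only the $S_{j,l}$ with $l<k-1$, the $H_{j,l}$, and
coefficients of lower order in $t$. This proves (a).

For (c), use the two recursions alternately. At order $t^j$,
equation~\eqref{eq:sys2} determines $H$, and then \eqref{eq:sys1}
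determines each $S_i$. Suppose that the degree bound holds at lower orders
and that $k+1>2j\geq2$. Then the lower orders contribute nothing to the
coefficient of $t^jz^{-k-1}$ in $(S_1\cdots S_mH)^k$, and neither does the
right-hand side of \eqref{eq:sys2}, since $k\neq j$. So the recursion is
solved by $H_{j,-k-1}=0$ for all such $k$.
\qed

\medskip
Given series $x_{ik}\in tK[[t]]$ tending $t$-adically to 0 as
$k\to\infty$, and $y_k\in K[[t]]$ with $y_1$ a unit, define centered
coordinates
  \beq u_i=\sum_{k\geq1}\left(p_{ik}\xi^k+x_{ik}\xi^{-k}\right)
    \quad(1\leq i\leq m),\qquad
    u_0=\sum_{k\geq1}\left(y_k\xi^k+q_kt^k\xi^{-k}\right).
    \label{eq:u} \eeq

\begin{lemma} \label{lem:mom}
Let $x_{ik}=k\,\partial F/\partial p_{ik}$ and
$y_k=kt^{-k}\,\partial F/\partial q_k$. Then $u_0,u_1,\dots,u_m$ all have
the same factor $H$.
\end{lemma}

\proof
We use a well-known operator, the specialization of Macdonald's operator
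\cite[Ch.~VI]{macd} to Schur functions; its classical limit is discussed
by Dubrovin \cite{dub}. For a polynomial $f$ in the power sums
$p_1,p_2,\dots$ let
  $$ \mathcal{D}f=[\xi^0]\,\exp\Big(\sum_k\frac{\alpha^k-1}{k}\,
    p_k\xi^k\Big)\,f\big(p_k+(1-\alpha^{-k})\xi^{-k}\big). $$
In $L$ variables $v_1,\dots,v_L$ the exponential equals
$\prod_j(1-v_j\xi)/(1-\alpha v_j\xi)$. Summing the residues at $\infty$
and at the points $1/(\alpha v_j)$ gives
  $$ \alpha^L\mathcal{D}f=f+(\alpha-1)\sum_j\prod_{l\neq j}
    \frac{\alpha v_j-v_l}{v_j-v_l}\,f(v_1,\dots,\alpha v_j,\dots,v_L). $$
By the bialternant formula, each Schur function $s_\mu$ is therefore an
eigenvector of $\mathcal{D}$.

Let $\mathrm{hk}_\mu$ be the product of the hook lengths of $\mu$, and
write $s_\mu(p_k)$ for $s_\mu$ as a polynomial in power sums. By
\cite[Prop.~2.2]{h-s-s} or \cite[Exer.~7.70]{ec2}, the coefficient of
$t^nq_{\lambda^0}p_{1,\lambda^1}\cdots p_{m,\lambda^m}$ in
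  $$ \cZ=\sum_\mu\left(\hbar^{|\mu|}\mathrm{hk}_\mu\right)^{m-1}
    s_\mu(t^kq_k/\hbar)\prod_{i=1}^m s_\mu(p_{ik}/\hbar) $$
is $\hbar^{(m-1)n-\sum\ell(\lambda^i)}/n!$ times the number of
factorizations of type $(\lambda^0,\dots,\lambda^m)$. Hence by
\eqref{eq:genus} and the exponential formula,
$\log\cZ=\hbar^{-2}F+O(1)$ as $\hbar\to0$.

Since the $s_\mu$ are eigenvectors, $\mathcal{D}\cZ$ does not depend on
which of the $m+1$ sets of power sums $\mathcal{D}$ acts on. Put
$\alpha=e^{\hbar\theta}$ and expand in $\theta$. If $\mathcal{D}$ acts on
the $p_{ik}/\hbar$, then it shifts $p_{ik}$ by
$k\hbar^2\theta\xi^{-k}+O(\hbar^3)$, so
  $$ \mathcal{D}\cZ/\cZ=[\xi^0]\exp\big(\theta u_i(\xi)+O(\hbar)\big). $$
If it acts on the $t^kq_k/\hbar$, we get the same expression with
$u_0(1/\xi)$ in place of $u_i(\xi)$. Setting $\hbar=0$ shows that
$[\xi^0]u_i^j=[\xi^0]u_0^j$ for all $j\geq1$. Now apply \eqref{eq:H}.
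\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm1}.}
Let $S_1,\dots,S_m,H$ be the solution given by Lemma~\ref{lem:tri}(c), and
put $S_0=S_1\cdots S_m$. For $0\leq i\leq m$ let $u_i$ be the inverse of
$zS_iH$. By Lemma~\ref{lem:lag} these coordinates have the form
\eqref{eq:u} for certain series $x_{ik}$ and $y_k$. We first show that
these series are given by the partial derivatives of a single function,
and then that this function is $F$.

Let $\delta$ and $\delta'$ be partial derivatives with respect to two of
the indeterminates. For a centered coordinate $u$ set
  $$ \Omega(u)=\sum_{k\geq1}\frac1k
    \left(\delta a_k\,\delta'b_k-\delta'a_k\,\delta b_k\right). $$
Let $U$ be a primitive of $(\delta u)\,d\xi/\xi$, and define $U'$
similarly from $\delta'$. Then $\Omega(u)=\Res U\,dU'$. Differentiating
the identity $u(zSH)=z$ at fixed $z$ gives
  $$ dU=-\left(\frac{\delta S}{S}+\frac{\delta H}{H}\right)dz. $$
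Up to a constant, then, $U=-U_+-U_-$. Here $U_+\in zK[[z,t]]$ is a
primitive of $\delta S/S$, and $U_-\in z^{-1}K[z^{-1}][[t]]$ is a
primitive of $\delta H/H$, which exists because $[z^{-1}]H=0$. Since
$\Res U_+\,dU_+'=\Res U_-\,dU_-'=0$, we obtain
  $$ \Omega(u)=\Res\left(U_+\,dU_-'-U_+'\,dU_-\right). $$
For fixed $H$ this expression is additive when factors $S$ are multiplied.
Therefore $\Omega(u_0)=\Omega(u_1)+\cdots+\Omega(u_m)$, which says exactly
that the 1-form
  $$ \Theta=\sum_{i,k}\frac{x_{ik}}{k}\,dp_{ik}
     +\sum_k\frac{t^ky_k}{k}\,dq_k $$
is closed. The system involves $t$ and $q_k$ only through $t^kq_k$, so the
coefficient of $t^n$ in $\Theta$ is homogeneous of degree $n$ if we set
$\deg q_k=k$. It vanishes for $n=0$. By Euler's identity
$\Theta=d\widetilde F$ for some $\widetilde F\in tK[[t]]$.

Thus $\widetilde F$ satisfies the conclusion of Lemma~\ref{lem:mom}, as
$F$ does. Let $I\subset K$ be the ideal generated by the $p_{ik}$ with
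$k\geq2$. We claim that $F\equiv\widetilde F\pmod{I^d}$ for all $d\geq1$.

Modulo $I$ the solution of \eqref{eq:sys1} is $S_i=1/p_{i1}$, so that
$y_1\equiv p_{11}\cdots p_{m1}$ and $y_k\equiv0$ for $k\geq2$. Hence
$\widetilde F\equiv tq_1p_{11}\cdots p_{m1}$. The same holds for $F$,
since identity permutations are transitive only when $n=1$.

Now assume the claim for $d$. Then $F$ and $\widetilde F$ give the same
$u_0$, and hence the same $H$, modulo $I^d$. By Lemma~\ref{lem:tri}(a),
applied over $K/I^d$, they give the same $u_i$ modulo $I^d$. So
$\partial(F-\widetilde F)/\partial p_{ik}\equiv0\pmod{I^d}$ for all $i$
and all $k\geq2$, and the claim follows for $d+1$.

We conclude that $F=\widetilde F$, and \eqref{eq:grad} follows from
\eqref{eq:ab}. Finally, by \eqref{eq:H},
  $$ N=\sum_kq_kt^ky_k=\tfrac12[\xi^0]u_0^2=-[z^{-2}]H. \eqno{\qed} $$

\medskip
\textsc{Note.} At $t=0$ we have $H=1$, and $zS_i$ is the compositional
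inverse of $\sum_kp_{ik}z^k$. The series $y_k$ then counts the genus zero
factorizations of a fixed $k$-cycle, and \eqref{eq:grad} becomes the
formula of \cite{g-j} in the multiplicative form given in \cite{n-s}. Thus
the passage from one cycle to an arbitrary cycle type is accounted for
entirely by the common factor $H$.

\begin{corollary} \label{cor:poly}
Let $d$ be the sum over $i$ of the number of distinct parts of
$\lambda^i$. Then $h(\lambda^0,\dots,\lambda^m)$ can be computed in time
$n^{O(d)}$.
\end{corollary}

\proof
By Lemma~\ref{lem:tri}(c), all our series lie in the ring spanned by the
monomials $t^jz^l$ with $2j+l\geq0$. The monomials with $j>n$ or $2j+l>2n$
span an ideal, and the quotient has dimension $O(n^2)$. The recursions in
the proof of that lemma can be carried out in the quotient, and they yield
$[t^n]N=-H_{n,-2}$. They take $(mn)^{O(1)}$ operations, with divisions
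only by the $p_{i1}$ and by integers $k\leq2n+1$.

Set to zero every indeterminate other than the $p_{i1}$ and those that
occur in $q_{\lambda^0}p_{1,\lambda^1}\cdots p_{m,\lambda^m}$. At most
$2d$ remain, and $[t^n]N$ has degree at most $n$ in each. Evaluate it on
the grid with coordinates in $\{1,\dots,n+1\}$, modulo a prime greater
than $2n+1$, and interpolate. Since $h\leq n!^m$ and $m<d$, the Chinese
remainder theorem recovers $h$ from the first $(dn)^{O(1)}$ such primes.
\qed

\medskip
In particular, for fixed $d$ one can decide in polynomial time whether a
rational function with the prescribed ramification exists.

\section{Planar maps of bounded degree.} \label{sec3}
Give a rooted planar map the weight $p_{1k}\in\cc$ for each vertex of
degree $k$, and $p_{2k}\in\cc$ for each face of degree $k$. Let $\nu_n$ be
the total weight of the maps with $n$ edges. If we take $m=2$, $q_2=1$,
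and $q_k=0$ for $k\neq2$, then $N=\sum_{n\geq1}\nu_n\tau^n$ with
$\tau=t^2$.

\begin{theorem} \label{thm2}
There are constants $\rho>1$ and $\varepsilon>0$ with the following
property. If
  $$ \|p-1\|:=\sum_{i=1}^2\sum_{k\geq1}|p_{ik}-1|\,\rho^{-k}
    <\varepsilon, $$
then
  $$ \nu_n=C\beta^nn^{-5/2}\big(1+O(1/n)\big) $$
for some nonzero $C$ and $\beta$. As $\|p-1\|\to0$ we have
$C\to2/\sqrt\pi$ and $\beta\to12$.
\end{theorem}

Taking all the weights to be 0 or 1 gives the following result.

\begin{corollary} \label{cor:bd}
There is a constant $D_0$ such that if $V_1$ and $V_2$ are any sets of
positive integers containing $1,2,\dots,D_0$, then the number of rooted
planar maps with $n$ edges, vertex degrees in $V_1$, and face degrees in
$V_2$ is asymptotic to $C\beta^nn^{-5/2}$ for some $C,\beta>0$.
\end{corollary}

By Tutte's bijection between maps and quadrangulations, the same form of
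estimate holds for rooted quadrangulations with $n$ faces and maximum
vertex degree at most $D$, for each $D\geq D_0$.

The reason that Theorem~\ref{thm1} can be perturbed is that when all the
weights are 1, formula \eqref{eq:S} gives $S_i^{-1}=1+z$ regardless of the
values of the $x_{ik}$. To exploit this we need some facts about the
unweighted case. Let
  $$ \cS=\left\{\tfrac16\big(1-\sqrt{1-12\tau}\,\big)\,:\,
     |\tau|\leq\tfrac1{12}\right\}. $$
For $s$ in or near $\cS$ put $\tau=s(1-3s)$, $\kappa=1/(1-3s)$, and
  \beq \Lambda=1+3s\eta+s\eta^2,\qquad w=\frac{1+\eta}{\Lambda},\qquad
    Z=\frac{\kappa(1+\eta)\Lambda}{\eta}. \label{eq:par} \eeq

\begin{lemma} \label{lem:base}
There is $\rho_*>1$ such that the following holds for all $s$ in a
neighborhood of $\cS$. The inverse function $\eta(w)$ with $\eta(0)=-1$ is
holomorphic and injective for $|w|<\rho_*$, with $\eta(1)=0$. As a
function of $w$ on this disk, $Z$ is injective, and
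$M(w)=Z-1/(w-1)$ is holomorphic with $M(0)=1$.
\end{lemma}

\proof
Let $s\in\cS$. The Taylor coefficients of $s$ as a function of $\tau$ are
nonnegative, so $|s|\leq1/6$. Solving \eqref{eq:par} for $\eta$ gives
  $$ 1+\eta=\frac{2(1-2s)w}{1-sw+\sqrt\Delta},\qquad
     \Delta=1-2sw-(s+3\tau)w^2. $$
For $|w|<6/5$ we have $|\Delta-1|<\frac13\cdot\frac65+
\frac5{12}\cdot\frac{36}{25}=1$. So $\eta$ is holomorphic there, and it is
injective because $w$ is a rational function of $\eta$. At $w=1$ we have
$\sqrt\Delta=1-3s$, so $\eta=0$, and $Z$ has a simple pole with residue 1.
This proves everything except the injectivity of $Z$.

The function $x=wZ=\kappa(1+\eta)^2/\eta$ is invariant under
$\eta\mapsto1/\eta$. With $M_1=(1-4s)\kappa^2$, direct computation gives
  $$ Z(\eta)+Z(1/\eta)=x+\tau x^2,\qquad
     Z(\eta)Z(1/\eta)=x\left(\tau x^2-\tau x+1-\tau M_1\right). $$
Substituting $x=wZ$ in the resulting quadratic equation for $Z$, we get
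  \beq \tau Z^2w^3-\tau Z(Z+1)w^2-(Z-1+\tau M_1)w+Z=0.
    \label{eq:cubic} \eeq
In terms of $M$ this reads
  $$ M=1+\tau w^2M^2+\tau w\,\frac{wM-M_1}{w-1}, $$
and it forces $M_1=M(1)$. This is Tutte's equation \cite{tutte2}. Hence
$M$ is the generating function for rooted planar maps by edges and root
degree, and its coefficients are nonnegative. At $s=1/6$ we have
$M=2\Lambda(2-\eta)/(3-\eta)$, so $M(1)=4/3$ and $M'(1)=8/9$. Consequently
  $$ |M(w)|\leq\tfrac43,\qquad|M'(w)|\leq\tfrac89
     \qquad(s\in\cS,\ |w|\leq1). $$

Define
  $$ R(w_1,w_2)=1-(w_1-1)(w_2-1)\,\frac{M(w_1)-M(w_2)}{w_1-w_2}, $$
extended continuously to the diagonal. Then
  $$ Z(w_1)-Z(w_2)=\frac{(w_2-w_1)\,R(w_1,w_2)}{(w_1-1)(w_2-1)}. $$
By compactness it suffices to show that $R\neq0$ for $s\in\cS$ and
$|w_1|,|w_2|\leq1$. Suppose that $R=0$. Then $\tau\neq0$ and
  \beq |w_1-1|\,|w_2-1|\geq\tfrac98. \label{eq:far} \eeq
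Moreover $Z$ takes the same finite value at $w_1$ and $w_2$, and for this
value they are two roots of \eqref{eq:cubic}, counted with multiplicity.
The value is not 0, since for $Z=0$ the left-hand side of \eqref{eq:cubic}
is the nonzero linear polynomial $(1-\tau M_1)w$. So there is a third root
$w_3$, with
  $$ w_1w_2w_3=-\frac1{\tau Z},\qquad w_1+w_2+w_3=1+\frac1Z. $$
Thus $12/|Z|\leq|w_3|\leq3+1/|Z|$, whence $|Z|\geq11/3$. But then
$|w_j-1|^{-1}\geq\frac{11}3-\frac43=\frac73$ for $j=1,2$, contradicting
\eqref{eq:far}.
\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm2}.}
Fix radii $1<\rho<\rho_1<\rho_2<\rho_*$. Write $\langle f\rangle$ for the
mean value of $f$ on the circle $|w|=\rho$. Let $\mathcal{B}$ be the
Banach space of functions that are continuous for $|w|\leq\rho$,
holomorphic inside, and zero at $w=0$. Put $P_i(w)=\sum_kp_{ik}w^{-k}$, so
that $|P_i-1/(w-1)|\leq\|p-1\|$ for $|w|\geq\rho$. Throughout, $o(1)$
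refers to the limit $\|p-1\|\to0$. The proof has four steps.

\medskip
\emph{Step 1: an analytic system.} For $s$ near $\cS$, the function
$X=\kappa/\eta(w)$ maps the disk $|w|<\rho_*$ conformally onto a domain in
the Riemann sphere that contains $\infty$ and $-\kappa$ but not 0. Let
$\gamma_j$ be the image of the circle $|w|=\rho_j$, oriented
counterclockwise. Thus $\gamma_2$ lies inside $\gamma_1$, and 0 lies
inside $\gamma_2$. Let $\cA$ be the closed annulus between the two curves.

The unknowns are $W_1,W_2\in\mathcal{B}$ and $z_0,z_1\in\cc$. We put
$c=s\kappa^3$ and
  $$ z(X)=X+z_0+z_1X^{-1}+cX^{-2}. $$
The \emph{base point} over $s$ is given by $p_{ik}=1$, $W_i=M-1$,
$z_0=6c/\kappa^2$ and $z_1=4c/\kappa$. At this point $z(X)=Z-1$. Near a
base point, and for $z$ near $z(\cA)$, define
  \beq A_i(z)=\exp\big\langle\log\big(w\,(P_i(w)+W_i(w)-z)\big)
    \big\rangle. \label{eq:A} \eeq
To see that this makes sense, let all weights be 1 and write
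  $$ w\,(P_i+W_i-z)=\frac{w}{w-1}\,g(w),\qquad g(w)=1+(w-1)(W_i(w)-z). $$
At the base point $g=(w-1)(Z-1-z)$, which has no zero in $|w|\leq\rho$
because $Z$ is injective. The same is true for nearby $W_i$ and $z$. Hence
the logarithm exists, and $A_i(z)=g(0)$. That is,
  \beq A_i(z)=1+z\quad\mbox{for all $W_i$ near $M-1$, if all weights
    are 1.} \label{eq:const} \eeq
For nearby weights the logarithm exists by continuity.

At the base point $1+z(X)$ has exactly one zero and one pole outside
$\gamma_2$, and both are outside $\gamma_1$. So
$\Phi(X)=A_1(z(X))A_2(z(X))$ has winding number zero on $\cA$. By Cauchy's
formula it factors as $\Phi=\Phi_+\Phi_-$, where $\Phi_+$ is holomorphic
and nonzero on and inside $\gamma_1$, while $\Phi_-$ is holomorphic and
nonzero on and outside $\gamma_2$, with $\Phi_-(\infty)=1$. Write
$\log\Phi_+=\varphi_0+\varphi_1X+\varphi_2X^2+\cdots$ and
  $$ \xi_0=\frac{X}{\Phi_+(X)},\qquad
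     \xi_i=\frac{X\Phi_-(X)}{A_i(z(X))}\quad(i=1,2),\qquad
     T=\frac{c}{\Phi_+(0)^2}. $$
Our system is
  \begin{gather}
   z_1=2c\varphi_1,\qquad z_0=2c(\varphi_2+\varphi_1^2),\label{eq:E1}\\
   W_i(w)=\frac1{2\pi\sqrt{-1}}\oint_{\gamma_1}
     \log\big(1-w\xi_i(X)\big)\,dz(X)\qquad(i=1,2).\label{eq:E2}
  \end{gather}
Equation \eqref{eq:E1} says that
  \beq z(X)=T\xi_0^{-2}+f(X),\quad\mbox{with $f$ holomorphic inside
    $\gamma_1$ and $f(0)=0$.} \label{eq:E1b} \eeq
(This type of parametrization is standard when only two cycle types are
recorded; cf.\ \cite{bccg}.)

At the base point $\Phi_+=(X+\kappa)^2$, $\Phi_-=\Lambda^2$, and
$\xi_1=\xi_2=\Lambda/(1+\eta)$. So $|\xi_i|=1/\rho_1$ on $\gamma_1$, and
the right-hand side of \eqref{eq:E2} lies in $\mathcal{B}$. One checks
\eqref{eq:E1} directly, and \eqref{eq:E2} by changing variables back to
the circle of radius $\rho_1$, on which $Z-1=1/(w-1)+W_i(w)$. Thus the
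base point is a solution, with $T=s(1-3s)$. Near it, both sides of the
system are holomorphic functions of $s$, the weights and the unknowns, and
they are unchanged by small deformations of the contours.

We claim that the linearization with respect to the unknowns is invertible
at the base point over each $s\in\cS$. By \eqref{eq:const} the right-hand
sides do not depend on $W_1$ and $W_2$ when the weights are 1. So the
linearization is block triangular with an identity block, and we need only
consider \eqref{eq:E1} as a system in $z_0,z_1$. Let $-r$ be the zero of
$1+z(X)$ near $-\kappa$. Then $\Phi_+=(X+r)^2$, and \eqref{eq:E1} becomes
$z_1=4c/r$, $z_0=6c/r^2$. A vector in the kernel is therefore determined
by the variation $\delta r$ that it induces. It annihilates the
differential of $1+z(-r)=1-r+3c/r^2$, so $(1+6s)\,\delta r=0$. Since
$-1/6\notin\cS$, the claim follows.

Now apply the implicit function theorem and the compactness of $\cS$.
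There is a fixed neighborhood of $\cS$ on which, for $\|p-1\|$ small, the
system has a solution that is holomorphic in $s$ and differs from the base
point by $o(1)$, uniformly. (The local solutions agree on overlaps by
local uniqueness.) We now regard $T$ as a function of $s$ along this
solution, and we put
  $$ J(s)=\langle P_1W_1\rangle. $$
Then $T(s)=s(1-3s)+o(1)$ and $J(s)=(1-4s)\kappa^2-1+o(1)$, uniformly.

\medskip
\emph{Step 2: the system counts maps.} We show that
$J(s)=\sum_n\nu_nT(s)^n$ for $s$ near 0.

At the base point over $s=0$ we have $z=X=1/(w-1)$. The argument leading
to \eqref{eq:const} then applies to every $z$ on or inside $\gamma_1$. So
for $s$ near 0, formula \eqref{eq:A} defines $A_i$ as a nonvanishing
holomorphic function on that whole region. At $s=0$, equation
\eqref{eq:E1} gives $z(X)=X$. Then $\Phi_-=1$, the function $\xi_i$ is
holomorphic inside $\gamma_1$, and \eqref{eq:E2} gives $W_i=0$. Also
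$T(0)=0$ and $T'(0)\neq0$, so we may set $T(s)=t^2$ and expand everything
in powers of $t$.

The Taylor coefficients of $z(X)$, $\Phi_\pm$ and $\xi_i$ are meromorphic
inside $\gamma_1$, with no pole except at $X=0$. So the contour integrals
become residues at 0, and our equations hold in $\cc((X))[[t]]$, with
$\Phi_+\in\cP$ and $\Phi_-\in\cM$. In particular \eqref{eq:E2} shows that
$W_i=\sum_kx_{ik}w^k$ lies in $t\,\cc[w][[t]]$, and that
  \beq kx_{ik}=-\Res\xi_i^k\,dz. \label{eq:xik} \eeq

Put $S_i=1/A_i\in\cP$, and define $H\in\cM$ by $zH(z)=X\Phi_-(X)$, where
$z=z(X)$. Then $\xi_i=zS_iH$ for $i=1,2$, and $\xi_0=zS_1S_2H$. By
\eqref{eq:E1b}, $z$ is a centered coordinate in the variable $\xi_0$, with
negative part $t^2\xi_0^{-2}$. By Lemma~\ref{lem:lag}, $[z^{-1}]H=0$ and
\eqref{eq:sys2} holds.

Next consider $u_i=\sum_k(p_{ik}\xi^k+x_{ik}\xi^{-k})$ for $i=1,2$. The
function $wP_i(w)$ has no zero for $\rho\leq|w|\leq\infty$. So the Taylor
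coefficients in $z$ and $t$ of the logarithm in \eqref{eq:A} have no pole
in this region except at $w=\infty$, and their mean values are their
constant terms as Laurent series in $\xi=1/w$. Comparison with
\eqref{eq:S} shows that the first factor of $u_i$ is $S_i$. By
\eqref{eq:xik}, the inverse of $zS_iH$ has the same coefficients $b_k$ as
$u_i$. Lemma~\ref{lem:tri}(b) shows that it equals $u_i$, and so
\eqref{eq:sys1} holds.

By uniqueness, $S_1,S_2,H$ are the specializations of the series in
Theorem~\ref{thm1}. Therefore
  $$ N=-[z^{-2}]H=\tfrac12[\xi^0]u_1^2=\sum_kp_{1k}x_{1k}=J. $$

\medskip
\emph{Step 3: the critical point.} The function $T$ has a unique critical
point $s_c=1/6+o(1)$ near $1/6$, and it is simple. We show that
$J'(s_c)=0$.

Let $\delta$ denote the derivative with respect to $s$ at $s_c$. It is
taken at fixed $X$, except that $\delta W_i$ is taken at fixed $w$, and
$L_i=\delta A_i/A_i$ is taken at fixed $z$. By \eqref{eq:A},
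  $$ L_i(z)=\left\langle\frac{\delta W_i}{P_i+W_i-z}\right\rangle. $$
At a base point, $1/(P_i+W_i-z)$ is holomorphic for $|w|\leq\rho$, so this
mean value vanishes for every $\delta W_i\in\mathcal{B}$. Hence, with the
supremum norm on $z(\cA)$,
  \beq \|L_i\|\leq o(1)\,\|\delta W_i\|. \label{eq:small} \eeq

For a function $g$ of $X$ and $s$, define the differential
  $$ \omega(g)=\frac{\delta g\,dz-\delta z\,dg}{g}. $$
Then $\omega(g_1g_2)=\omega(g_1)+\omega(g_2)$ and
$\omega(A_i(z(X)))=L_i\,dz$. Consequently
  $$ \omega(X\Phi_-)-\omega(\xi_0)=(L_1+L_2)\,dz\qquad\mbox{on }\cA. $$
Since $\delta T=0$, equation \eqref{eq:E1b} gives
$\omega(\xi_0)=(\delta\xi_0\,df-\delta f\,d\xi_0)/\xi_0$, which is
holomorphic inside $\gamma_1$. On the other hand, $\omega(X\Phi_-)/dX$ is
holomorphic outside $\gamma_2$ and vanishes at $\infty$. It is therefore
the Cauchy integral of $-(L_1+L_2)\,dz$ over $\gamma_2$, and on $\gamma_1$
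it is $O(\|L_1\|+\|L_2\|)$. The same bound holds for
$\omega(\xi_i)=\omega(X\Phi_-)-L_i\,dz$, for $i=1,2$.

Differentiating \eqref{eq:E2} and integrating by parts, we get
  $$ \delta W_i(w)=-\frac1{2\pi\sqrt{-1}}\oint_{\gamma_1}
     \frac{w\xi_i}{1-w\xi_i}\,\omega(\xi_i). $$
Thus $\|\delta W_i\|=O(\|L_1\|+\|L_2\|)$, with a constant independent of
the weights. Together with \eqref{eq:small}, this forces
$\delta W_1=\delta W_2=0$ when $\|p-1\|$ is small. So $J'(s_c)=0$.

\medskip
\emph{Step 4: the singular expansion.} Let $\tau_c=T(s_c)=1/12+o(1)$.
Since $1-12s(1-3s)=(1-6s)^2$, on a slightly smaller fixed neighborhood of
$\cS$ we can write
  $$ 1-T(s)/\tau_c=\psi(s)^2, $$
where $\psi$ is holomorphic and $\psi(s)=1-6s+o(1)$. In particular
$\psi(0)=1$. After shrinking the neighborhood once more, $\psi$ is
injective, and its image contains a fixed neighborhood of
$1-6\cS=\{\sqrt{1-y}\,:\,|y|\leq1\}$. Put $Y=J\circ\psi^{-1}$. By Step 2,
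  $$ \sum_{n\geq1}\nu_n\tau^n=Y\left(\sqrt{1-\tau/\tau_c}\,\right) $$
for small $\tau$. The right-hand side is holomorphic for $\tau/\tau_c$ in
a disk of radius greater than 1, slit along $[1,\infty)$. By Step 3 we
have $Y'(0)=0$. In the unweighted case
  $$ Y(\psi)=\frac{4(1+2\psi)}{3(1+\psi)^2}-1
     =\frac13-\frac43\psi^2+\frac83\psi^3-\cdots, $$
so in general the coefficient $Y_3$ of $\psi^3$ is $8/3+o(1)$. The
transfer theorem \cite[Ch.~VI]{f-s} now gives
  $$ \nu_n=\frac{3Y_3}{4\sqrt\pi}\,\tau_c^{-n}n^{-5/2}
     \big(1+O(1/n)\big), $$
which completes the proof.
\qed

\medskip
The proof does not give an explicit value of $D_0$. Some restriction is
necessary. If all vertices and faces have degree at most 4, then the
associated quadrangulation is nonnegatively curved, and the number of maps
grows only polynomially \cite{e-s}. Does Corollary~\ref{cor:bd} hold with
$D_0=5$?

We have treated only genus zero. Is there an analogue of
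Theorem~\ref{thm1} for each fixed genus? And does the relation
$S_0=S_1\cdots S_m$ have a bijective explanation?

\end{document}
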